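\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\nrm}[2]{\left\|{#1}\right\|_{#2}}
\newcommand{\Ent}{\mathsf H}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\ri}{\rho_\infty}

\title{The critical mass of the two-dimensional gravitational\\ Vlasov-Poisson-Fokker-Planck system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the large time behaviour of self-gravitating Brownian particles with inertia in the plane, without smallness or symmetry assumptions. A solution of the Vlasov-Poisson-Fokker-Planck system is bounded uniformly in time if and only if its mass is less than $8\pi$, the threshold given by the logarithmic Hardy-Littlewood-Sobolev inequality. Below this mass, solutions relax exponentially fast in a harmonic potential, and spread like the self-similar Keller-Segel solution when there is no confinement. Above it, they collapse at an exponential rate. The key step is a velocity averaging estimate which turns a bound on the entropy into a pointwise bound, although the force is supercritical for the scaling of the kinetic Fokker-Planck operator.
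\end{abstract}

\noindent{\small\emph{Keywords:} logarithmic Hardy-Littlewood-Sobolev inequality; Vlasov-Poisson-Fokker-Planck system; critical mass; entropy methods; averaging lemmas. \emph{MSC 2020:} 35Q83; 35Q84; 35B40; 26D10.}

\section{Main results and motivation}\label{Sec:Intro}

For $(x,v)\in\R^2\times\R^2$, let us consider the \emph{gravitational Vlasov-Poisson-Fokker-Planck system}
\begin{equation}\label{VPFP}
\partial_tf+v\cdot\nabla_xf-\nabla_x(V+\phi)\cdot\nabla_vf=\gamma\,\nabla_v\cdot(v\,f+\nabla_vf)\,,\qquad\phi=\frac M{2\pi}\,\log|\cdot|*\rho\,,\quad\rho=\int_{\R^2}f\,dv\,.
\end{equation}
The unknown $f(t,\cdot)$ is a probability density, $M>0$ is the \emph{mass} and $\gamma>0$ the \emph{friction}. Unless otherwise stated, the \emph{external potential} is $V(x)=\frac\kappa2|x|^2$ with $\kappa\in\{0,1\}$; a scaling reduces any $\kappa>0$ to $\kappa=1$. By a \emph{solution} we mean a nonnegative, weakly continuous distributional solution on $[0,\infty)$ such that $\nrm{f(t)}\infty$ and $\iint(|x|^2+|v|^2)\,f\,dx\,dv$ are locally bounded in $t$.

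We write $G(v)=\frac1{2\pi}e^{-|v|^2/2}$ and $\Ent(f|g)=\int f\log(f/g)$. For $M<8\pi$, we denote by $\ri$ the unique bounded solution of
\begin{equation}\label{PB}
\rho=\frac{e^{-V-\phi}}{\int_{\R^2}e^{-V-\phi}\,dx}\,,\qquad\phi=\frac M{2\pi}\,\log|\cdot|*\rho\,,
\end{equation}
with $V=\frac12|x|^2$, and set $f_\infty=\ri\,G$. Our main result is the following \emph{critical mass} theorem.

\begin{theorem}\label{Thm:Main} Let $\gamma>0$, $\kappa\in\{0,1\}$ and let $f$ be a solution of~\eqref{VPFP}. Then
\[
\sup_{t\ge0}\nrm{f(t)}\infty<\infty\quad\Longleftrightarrow\quad M<8\pi\,.
\]
More precisely, the following holds.
\begin{enumerate}
\item[\rm(i)] If $M<8\pi$ and $\kappa=1$, then $\Ent(f(t)|f_\infty)\le C\,e^{-\lambda t}$, where $\lambda>0$ depends only on $M$ and $\gamma$.
\item[\rm(ii)] If $M<8\pi$ and $\kappa=0$, then $\nrm{\rho(t)}{5/3}\le C\,(1+t)^{-2/5}$ and
\[
\lim_{t\to\infty}\iint_{\R^2\times\R^2}\Big|\tfrac{2t}\gamma\,f\Big(t,\sqrt{\tfrac{2t}\gamma}\,x,v\Big)-f_\infty(x,v)\Big|\,dx\,dv=0\,.
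\]
\item[\rm(iii)] If $M=8\pi$ and $\kappa=1$, then $\int_{\R^2}|x|^2\rho(t,x)\,dx\to0$ as $t\to\infty$.
\item[\rm(iv)] If $M>8\pi$, then $\nrm{f(t)}\infty\ge c\,e^{2\gamma(1-8\pi/M)\,t}$. Moreover, if $M'<8\pi$ and $0<\lambda<\gamma\,(1-8\pi/M)^2$, then for all large $t$ there is a disk $B_t$ of radius $e^{-\lambda t}$ such that $M\int_{B_t}\rho(t,x)\,dx>M'$.
\end{enumerate}
The constants $C$ and $c>0$ may depend on the solution.\end{theorem}

For any mass, the maximum principle gives
\begin{equation}\label{MaxP}
\nrm{f(t)}\infty\le e^{2\gamma t}\,\nrm{f(0)}\infty\,.
\end{equation}
Hence the collapse in (iv) takes an infinite time, and exponential growth is the correct order. In (ii), the decay rate of $\rho$ is optimal and the limit keeps track of the nonlinearity, since $\ri$ is not a Gaussian. Three points are not settled here: the rate $\lambda$ in (i) is not explicit, no rate is given for the $\mathrm L^1$ convergence in (ii), and for $M=8\pi$, $\kappa=0$ we prove only that solutions are unbounded.

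Let us explain where the threshold comes from. With $\chi:=M/(8\pi)$, the \emph{free energies} of $\rho$ and $f$ are
\[
\mathcal F[\rho]:=\int\rho\log\rho\,dx+\int V\rho\,dx+\mathcal P[\rho]\,,\qquad\E[f]:=\Ent(f|\rho\,G)+\mathcal F[\rho]\,,
\]
where $\mathcal P[\rho]:=2\chi\iint\rho(x)\,\rho(y)\log|x-y|\,dx\,dy$. The \emph{logarithmic Hardy-Littlewood-Sobolev inequality} of E.~Carlen and M.~Loss~\cite{CL} and W.~Beckner~\cite{Be} reads
\begin{equation}\label{logHLS}
\mathcal P[\rho]\ge-\,\chi\int\rho\log\rho\,dx-\chi\,(1+\log\pi)\,.
\end{equation}
J.~Dolbeault and X.~Li~\cite{DoLi} generalized it to external potentials of logarithmic growth, in order to bound the free energy of drift-diffusion-Poisson systems from below. The question behind such bounds is whether they govern the dynamics. In the attractive regime, the answer is known for the Keller-Segel equation, which is the high friction limit of~\eqref{VPFP}. If $M<8\pi$, its solutions converge, in self-similar variables, to $\ri$: see~\cite{BDP}, and~\cite{CD,EM} for rates. We take from this theory the fact that, for $M<8\pi$ and $V=\frac12|x|^2$, Problem~\eqref{PB} has exactly one bounded solution, which is smooth, radial, and is the unique minimizer of $\mathcal F$ among probability densities (see~\cite{BDP,CD}, which rely on~\cite{Na,BKLN}).

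At the kinetic level, global existence in the plane has long been known for all masses~\cite{NPT,De,Vic}, so that a threshold can only show up as $t\to\infty$. It appears in the virial analysis of P.-H.~Chavanis and C.~Sire~\cite{CS}, and T.~Goudon~\cite{Go} justified the high friction limit on bounded time intervals. The large time behaviour with an external potential was studied in~\cite{BD}. Rates of convergence were obtained for weak coupling~\cite{HT}, for the linearized repulsive system~\cite{ADLT}, and near equilibrium~\cite{To,GH}, where~\cite{GH} allows for a weak attraction. For asymptotics without confinement, see~\cite{CSV} in dimension three and~\cite{Ka} for small solutions. To our knowledge, neither a bound uniform in time nor convergence was known for general data in the whole range $M<8\pi$.

The obstruction is the following. The kinetic Fokker-Planck operator has the scaling $(t,x,v)\mapsto(\ell^2t,\ell^3x,\ell v)$, for which the critical space for the force is $\mathrm L^6(\R^2)$, whereas a bound on the entropy places $\nabla\phi$ only in $\mathrm L^2_{\rm loc}$. The next result, valid for any mass, closes this gap.

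\begin{theorem}\label{Thm:Bound} Let $M>0$ and $V=\frac\kappa2|x|^2+V_1$, where $V_1$ is smooth with bounded gradient. If a solution of~\eqref{VPFP} satisfies
\begin{equation}\label{Hyp}
\sup_{t\ge0}\left(\iint\big(|v|^2+\kappa\,|x|^2\big)f\,dx\,dv+\int\rho\log_+\rho\,dx\right)<\infty\,,
\end{equation}
then $\sup_{t\ge0}\nrm{f(t)}\infty<\infty$.\end{theorem}

Theorem~\ref{Thm:Bound} is proved in Section~\ref{Sec:Proof} and Theorem~\ref{Thm:Main} in Section~\ref{Sec:Csq}. The logarithmic potentials of~\cite{DoLi} are considered in Section~\ref{Sec:Log}.

\section{Proof of the uniform bound}\label{Sec:Proof}

We first collect some standard facts. Let us define $u$, $\Theta$ and $q$ by
\[
\rho\,u=\int v\,f\,dv\,,\qquad\rho\,\Theta=\int(v-u)\otimes(v-u)\,f\,dv\,,\qquad q(\Theta)=\operatorname{tr}\Theta-2-\log\det\Theta\,,
\]
and set $\mathsf e=\iint|v|^2f$, $\mathsf m=\int|x|^2\rho$, $I=\iint|\nabla_vf+v\,f|^2/f$. Splitting the $v$ integral at an optimized radius gives
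\begin{equation}\label{Interp}
\rho^2\le C\nrm f\infty\int|v|^2f\,dv\,,\qquad\nrm\rho{5/3}\le C\nrm f3^{3/5}\,\mathsf e^{2/5}\,.
\end{equation}
For any solution, $\rho\in\mathrm L^2$, $\rho\,u\in\mathrm L^{4/3}$ and $\nabla\phi\in\mathrm L^4\cap\mathrm H^1_{\rm loc}$, locally uniformly in $t$. Hence $\rho\,u\cdot\nabla\phi$ is integrable and the commutator lemma of~\cite{DL} applies. This justifies~\eqref{MaxP}, the equations for $\rho$ and $\rho\,u$, and the usual identities
\begin{gather}
\E'=-\,\gamma\,I\,,\qquad\Big(\tfrac12\,\mathsf e+\int V\rho\,dx+\mathcal P\Big)'=\gamma\,(2-\mathsf e)\,,\label{Energy}\\
Y'+\tfrac83\,\gamma\,J=4\,\gamma\,Y\,,\quad\mbox{where}\quad Y:=\nrm f3^3\,,\quad J:=\big\|\nabla_vf^{3/2}\big\|_2^2\,.\label{L3}
\end{gather}
Solutions exist for all bounded data with finite second moments, by the usual regularization of the kernel and the bounds~\eqref{MaxP} and~\eqref{Growth} below. Uniqueness is not needed. We shall also use
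\begin{equation}\label{Fisher}
\int\rho\,\big(|u|^2+q(\Theta)\big)\,dx\le2\,\Ent(f|\rho\,G)\le I\,,\qquad(\mathsf e-2)^2\le\mathsf e\,I\,.
\end{equation}
These follow from the entropy maximizing property of Gaussians, the Gaussian logarithmic Sobolev inequality, and $\mathsf e-2=\iint v\cdot(\nabla_vf+v\,f)$. Comparison with Gaussians also gives
\begin{equation}\label{Gauss}
\int|v|^2f\,dv\le4\int f\log\frac f{\rho\,G}\,dv+C\rho\,,\qquad\int\rho\log_-\rho\,dx\le\log(1+\mathsf m)+C\,.
\end{equation}
Throughout, $\omega(s):=30\,s^2(1-s)^2$ is a probability density on $(0,1)$, extended by $0$. Notice that $\omega\le2$ and that $\omega'^2/\omega$ is bounded.

\medskip For the Keller-Segel equation, $\mathrm L^p$ bounds go back to~\cite{JL} (also see~\cite{BDP}): the region where $\rho$ is large has small mass, so that its contribution is absorbed by the diffusion. Here there is no diffusion in $x$. We use instead the scaling $(t,x,v)\mapsto(\ell t,\ell x,v)$ of the transport operator, for which a force of size $1/|x|$ is critical. At small scales, the Fokker-Planck operator is then a lower order term in the equation, but it still provides regularity in $v$ through~\eqref{L3}. The tool is an averaging lemma with a full derivative in the source, in the spirit of~\cite{DLM,PS,Bo}.

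\begin{lemma}\label{Lem:Av} Let $\theta\in C_c^\infty(\R^2)$. There is a constant $C_\theta$ with the following property. If $g\in\mathrm L^1\cap\mathrm L^3$ and $h_\alpha$, $Z\in\mathrm L^1$ satisfy
\[
\partial_tg+v\cdot\nabla_xg=\sum_{|\alpha|\le2}\partial_v^\alpha h_\alpha+\nabla_v\cdot Z\quad\mbox{on}\quad\R\times\R^2\times\R^2\,,
\]
then
\[
\nrm{\theta*_vg}3\le\tfrac14\nrm g3+C_\theta\sum_{|\alpha|\le2}\nrm{h_\alpha}{3/2}+C_\theta\,\big\|(-\Delta_x)^{-1/2}Z\big\|_3\,.
\]
\end{lemma}
\begin{proof} Let $(\tau,k)$ be the Fourier variables of $(t,x)$. For $w\in\R^2$ and $\ell>0$, set $\sigma=\tau+k\cdot w$ and
\[
a_w=\frac{\ell^2|k|^2}{\sigma^2+\ell^2|k|^2}\,,\qquad b_w=\frac{-\,i\,\sigma}{\sigma^2+\ell^2|k|^2}\,,\qquad\mbox{so that}\quad a_w+i\,\sigma\,b_w=1\,.
\]
If $S$ is the right-hand side of the equation, then $\theta*_vg=\mathsf Ag+\mathsf BS$ with
\[
\widehat{\mathsf Ag}(v)=\int\theta(v-w)\,a_w\,\hat g(w)\,dw\,,\qquad\widehat{\mathsf BS}(v)=\int\theta(v-w)\,b_w\,\hat S(w)\,dw\,.
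\]
Up to a linear change of variables, $a_w$ is the Mikhlin multiplier $|k|^2/(\tau^2+|k|^2)$. Hence $\mathsf A$ is bounded on $\mathrm L^6$, uniformly in $\ell$. Integrating first in the direction of $k$, we find $\int|\theta(v-w)|\,a_w^2\,dw\le C\ell$. By the Cauchy-Schwarz inequality and Plancherel's theorem, $\mathsf A$ has norm at most $C\ell^{1/2}$ on $\mathrm L^2$. By interpolation, its norm on $\mathrm L^3$ is at most $C\ell^{1/4}$, and we fix $\ell$ so that this is less than $1/4$.

In $\mathsf BS$, we integrate by parts in $w$. This produces derivatives of $\theta$ and the symbols $\partial_w^\beta b_w$, $|\beta|\le2$. As functions of $(\sigma,k)\in\R^3\setminus\{0\}$, these symbols are smooth, homogeneous of degree $-1$ and independent of~$w$. The map $(\tau,k)\mapsto(\sigma,k)$ has determinant $1$. By Mikhlin's theorem and the Hardy-Littlewood-Sobolev inequality in $\R^3$, the corresponding operators map $\mathrm L^{3/2}_{t,x}$ into $\mathrm L^3_{t,x}$, uniformly in $w$. Similarly,
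\[
|k|\,\partial_w^\beta b_w=\sum_{j=1}^2\frac{k_j}{|k|}\,\big(k_j\,\partial_w^\beta b_w\big)
\]
is a multiplier on $\mathrm L^3_{t,x}$, uniformly in $w$. Minkowski's inequality and Young's inequality in $v$ complete the proof.\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Bound}] Constants may depend on the bound~\eqref{Hyp}, but not on time.

\smallskip\noindent1) \emph{Splitting of the force.} For $L>1$, let $\rho_1=\rho\,\mathbf 1_{\rho>L}$, $\rho_2=\rho-\rho_1$, and let $\phi_1$, $\phi_2$ be the corresponding potentials. Then $\nrm{\nabla\phi_2}\infty\le C\sqrt L$ and $\nrm{\rho_1}1\le C/\log L$. The Stein-Weiss inequality~\cite{SW}, which is here dual to Hardy's inequality in $\mathrm L^{3/2}(\R^2)$, states that
\[
\big\|(-\Delta)^{-1/2}\big(|\cdot-\,y|^{-1}g\big)\big\|_{\mathrm L^3(\R^2)}\le C\nrm g{\mathrm L^3(\R^2)}\quad\forall\,y\in\R^2\,.
\]
Integrating against $\rho_1(y)\,dy$, we obtain
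\begin{equation}\label{Hardy}
\big\|(-\Delta)^{-1/2}(g\,\nabla\phi_1)\big\|_{\mathrm L^3(\R^2)}\le\frac C{\log L}\,\nrm g{\mathrm L^3(\R^2)}\,.
\end{equation}
2) \emph{An estimate in $\mathrm L^3$.} Fix $t_0\ge0$ and let $Y_0=Y(t_0)$. By~\eqref{L3}, for $t\in[t_0,t_0+1]$ we have
\begin{equation}\label{Window}
e^{-4\gamma}\,Y(t_0+1)\le Y(t)\le e^{4\gamma}\,Y_0\,,\qquad\int_{t_0}^{t_0+1}J\,dt\le C_\gamma\,Y_0\,,
\end{equation}
where $C_\gamma$ depends only on $\gamma$. The function $g=\omega(t-t_0)\,f$ solves
\[
\partial_tg+v\cdot\nabla_xg=\omega'f+\nabla_v\cdot\big((\nabla V+\nabla\phi_2+\gamma\,v)\,g\big)+\gamma\,\Delta_vg+\nabla_v\cdot(g\,\nabla\phi_1)\,.
\]
We apply Lemma~\ref{Lem:Av} with $Z=g\,\nabla\phi_1$. The terms $h_\alpha$ are controlled by
\[
\big\|(1+|v|+|\nabla V|)\,f(t)\big\|_{3/2}\le\big\|(1+|v|+|\nabla V|)\sqrt f\big\|_2\,\big\|\sqrt f\big\|_6\le C\,Y(t)^{1/6}\,.
\]
Let $\theta$ be a probability density supported in the disk of radius $\delta$. Since $|a-b|^3\le|a^{3/2}-b^{3/2}|^2$ for $a,b\ge0$, we have $\nrm{g-\theta*_vg}3^3\le8\,\delta^2\int_{t_0}^{t_0+1}J\,dt$. Altogether,
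\[
\nrm g3\le2\,\big(C_\gamma\,\delta^2\,Y_0\big)^{1/3}+\Big(\frac14+\frac{C\,C_\theta}{\log L}\Big)\nrm g3+C_{\theta,L}\,Y_0^{1/6}\,.
\]
By~\eqref{Window} and $\int\omega^3\ge1$, we also have $Y(t_0+1)\le e^{4\gamma}\nrm g3^3$. We choose first $\delta$ small, depending only on $\gamma$, and then $L$ such that $C\,C_\theta/\log L\le1/4$. This yields
\[
Y(t_0+1)\le\tfrac14\,Y_0+C\sqrt{Y_0}\le\tfrac12\,Y_0+C\,.
\]
Hence $Y$ is bounded on $[0,\infty)$.

\smallskip\noindent3) \emph{An estimate in $\mathrm L^\infty$.} By~\eqref{Interp} and the Hardy-Littlewood-Sobolev inequality, $\nabla\phi$ is now bounded in $\mathrm L^{10}(\R^2)$, which is subcritical. Let $\mathsf S(t)$ be the semigroup of the linear equation with potential $\frac\kappa2|x|^2$. Its kernel is Gaussian, with widths of order $t^{3/2}$ in $x$ and $t^{1/2}$ in $v$ for $t\le1$. Thus, for $t\le1$ and $p\in\{10,\infty\}$,
\[
\nrm{\mathsf S(t)\,g}\infty\le C\,t^{-4}\nrm g1\,,\qquad\nrm{\mathsf S(t)\,\nabla_v\cdot(E\,g)}\infty\le C\,t^{-1/2-3/p}\nrm E{\mathrm L^p(\R^2)}\nrm g\infty\,.
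\]
For $\tau\le\min\{1,t\}$, Duhamel's formula on $[t-\tau,t]$ gives $\nrm{f(t)}\infty\le C\,\tau^{-4}+C\,\tau^{1/5}\sup_{s\le t}\nrm{f(s)}\infty$. We fix $\tau$ such that $C\,\tau^{1/5}\le1/2$ and use~\eqref{MaxP} for $t\le\tau$.\end{proof}

\section{Consequences}\label{Sec:Csq}

\subsection{Subcritical masses: boundedness and decay}\label{Sec:Sub}

Assume that $\chi<1$.

\medskip\noindent$\bullet$ \textit{\textbf{Confined case.}} If $\kappa=1$, Inequality~\eqref{logHLS} gives
\[
\E[f]\ge\Ent(f|\rho\,G)+(1-\chi)\int\rho\log\rho\,dx+\tfrac12\,\mathsf m-C\,.
\]
By~\eqref{Gauss}, an upper bound on $\E$ therefore controls $\mathsf e$, $\mathsf m$ and $\int\rho\log_+\rho$. Using~\eqref{Energy} and Theorem~\ref{Thm:Bound}, we find that $f$ is bounded and that $\int_0^\infty I\,dt<\infty$.

\medskip\noindent$\bullet$ \textit{\textbf{Unconfined case.}} If $\kappa=0$, we use a time-dependent rescaling, as in~\cite{DR}. Let $R''+\gamma\,R'=1/R$, $R(0)=1$, $R'(0)=0$. From $R'(t)=\int_0^te^{-\gamma\tau}R(t-\tau)^{-1}d\tau$ we read that $0\le R'\le1/\gamma$, that $R\to\infty$ and, by dominated convergence, that $R\,R'\to1/\gamma$. Hence $R^2\sim2t/\gamma$ and $R'/R=O(1/t)$. The function $\tilde f(t,x,v)=R^2f(t,R\,x,v+R'x)$ solves
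\begin{equation}\label{Resc}
\partial_t\tilde f+\frac1R\Big(v\cdot\nabla_x\tilde f-\big(x+\nabla\tilde\phi\big)\cdot\nabla_v\tilde f\Big)=\gamma\,\nabla_v\cdot\big(v\,\tilde f+\nabla_v\tilde f\big)+\frac{R'}R\,\nabla_v\cdot\big(v\,\tilde f\big)\,.
\end{equation}
Let $\tilde\E$ be its free energy for the potential $\frac12|x|^2$. By~\eqref{Fisher}, $(2-\tilde{\mathsf e})_+^2\le2\,\tilde I$, so that
\begin{equation}\label{AlmostMon}
\tilde\E'=-\,\gamma\,\tilde I+\frac{R'}R\,(2-\tilde{\mathsf e})\le-\,\frac\gamma2\,\tilde I+\frac1\gamma\Big(\frac{R'}R\Big)^2.
\end{equation}
The last term is integrable. As in the confined case, $\tilde{\mathsf e}$, $\tilde{\mathsf m}$ and $\int\tilde\rho\log_+\tilde\rho$ are bounded and $\int_0^\infty\tilde I\,dt<\infty$. Since $R\ge1$ and $R'$ is bounded, $f$ satisfies~\eqref{Hyp} and is therefore bounded.

\begin{lemma}\label{Lem:Decay} If $\chi<1$ and $\kappa=0$, then $\nrm{\rho(t)}{5/3}\le C\,(1+t)^{-2/5}$, that is, $\tilde\rho$ is bounded in $\mathrm L^{5/3}$.\end{lemma}
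\begin{proof} Let $[g]:=\int\nrm{g(\cdot,v)}{\mathrm L^{5/3}(\R^2)}dv$ and $n(t):=[f(t)]\ge\nrm{\rho(t)}{5/3}$. By H\"older's inequality, $n\le C\nrm f\infty^{2/5}(1+\mathsf e)^{3/5}$, so that $n$ is bounded.

The kernel of $\mathsf S(t)$ is $\Gamma_t\big(x-x'-\frac{1-e^{-\gamma t}}\gamma\,v',v-e^{-\gamma t}v'\big)$, where $\Gamma_t$ is a centered Gaussian density. Its conditional variances are of order $\ell_t:=\min\{t^3,t\}$ in $x$ and $\min\{t,1\}$ in $v$. A derivative in $v'$ thus costs a factor $C\,t^{-1/2}$, and Young's inequality in $x$ gives, for all $t>0$,
\[
[\mathsf S(t)\,g]\le C\,\ell_t^{-2/5}\nrm g1\,,\qquad[\mathsf S(t)\,\nabla_v\cdot(E\,g)]\le C\,t^{-1/2}\,\ell_t^{-1/8}\nrm E8\,[g]\,.
\]
By Duhamel's formula, if $1\le\tau\le t$, then
\[
n(t)\le C_1\,\tau^{-2/5}+C\,\tau^{3/8}\sup_{[t-\tau,t]}\big(n\nrm{\nabla\phi}8\big)\,.
\]
For $L>1$, the part of $\rho$ above the level $L/R^2$ has mass at most $C/\log L$. Splitting $\rho$ at this level and interpolating, we find
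\[
\nrm{\nabla\phi(t)}8\le C\nrm{\rho(t)}{8/5}\le C\Big(\frac L{1+t}\Big)^{3/8}+C\,(\log L)^{-1/16}\,n(t)^{15/16}\,.
\]
Fix $T>0$ and let $N=\sup_{t\le T}(1+t)^{2/5}\,n(t)$. Choose $t\le T$ such that $n(t)\ge\nu/2$, where $\nu:=N\,(1+t)^{-2/5}$. Then $n\le2\,\nu$ on $[t/2,t]$. We take
\[
\tau=\Lambda\,\nu^{-5/2}=\Lambda\,(1+t)\,N^{-5/2}\,.
\]
Since $\nu\le2\sup n$, we can fix $\Lambda$, independent of $T$, such that $\tau\ge1$ and $C_1\Lambda^{-2/5}\le1/4$. If $N^{5/2}\ge4\Lambda$, then $\tau\le t/2$ and we obtain
\[
\frac\nu2\le\frac\nu4+C\,\Big(\big(L\,N^{-5/2}\big)^{3/8}+(\log L)^{-1/16}\Big)\,\nu\,.
\]
With $L$ fixed large enough, this bounds $N$ independently of $T$.\end{proof}

\subsection{Estimates on time intervals}\label{Sec:Windows}

Equations~\eqref{VPFP} and~\eqref{Resc} have macroscopic equations of the same form,
\begin{equation}\label{Macro}
\partial_s\rho+\nabla\cdot(\rho\,u)=0\,,\qquad\partial_s(\rho\,u)+\nabla\cdot\big(\rho\,(u\otimes u+\Theta)\big)+\rho\,\nabla(V+\phi)=-\,a\,\rho\,u\,.
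\end{equation}
For~\eqref{VPFP}, $s=t$ and $a=\gamma$. For~\eqref{Resc}, we drop the tildes and take $ds=dt/R$, $a=\gamma\,R+R'$ and $V=\frac12|x|^2$. A \emph{window} is an interval of length $1$ in $s$, which we translate to $(0,1)$. On a window, let
\[
\D:=\int_0^1(1+a^2)\,I\,ds\,,\qquad\overline X:=\int_0^1\omega(s)\,X(s)\,ds\,.
\]
We denote by $\nrm\cdot*$ the norm dual to $\nrm\cdot\infty+\nrm{\nabla\,\cdot}\infty$. By~\eqref{Fisher} and the continuity equation,
\begin{equation}\label{Slow}
\nrm{\rho(s)-\rho(s')}*\le\sqrt\D\quad\forall\,s,\,s'\in[0,1]\,.
\end{equation}
Testing the momentum equation with $\omega\,\xi$ and using $|\Theta-\mathrm{Id}|\le C\,(\sqrt q+q)$, we get
\begin{equation}\label{Test}
\left|\int_0^1\omega\int\rho\,\big(\nabla\cdot\xi-\nabla(V+\phi)\cdot\xi\big)\,dx\,ds\right|\le C_\xi\,\big(\sqrt\D+\D\big)\quad\forall\,\xi\in C_c^\infty(\R^2;\R^2)\,.
\end{equation}

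\begin{lemma}\label{Lem:Limit} Consider a sequence of windows along which $\D\to0$, while $\nrm\rho{5/3}$ and $\int\rho\log(2+|x|)\,dx$ stay bounded. Along a subsequence, $\sup_s\nrm{\rho(s)-\rho_*}*\to0$, where $\rho_*$ solves~\eqref{PB}. Its potential satisfies $-\,C\le\phi_*\le4\chi\log(1+|x|)+C$.\end{lemma}
\begin{proof} Tightness and~\eqref{Slow} give the convergence to a probability density $\rho_*\in\mathrm L^{5/3}$ with finite logarithmic moment, and the bounds on $\phi_*$ follow. By symmetrization,
\begin{equation}\label{Sym}
\int\rho\,\nabla\phi\cdot\xi\,dx=2\chi\iint\frac{(x-y)\cdot(\xi(x)-\xi(y))}{|x-y|^2}\,\rho(x)\,\rho(y)\,dx\,dy\,.
\end{equation}
The kernel is bounded and continuous off the diagonal, so we can pass to the limit in~\eqref{Test} and get $\nabla\rho_*+\rho_*\nabla(V+\phi_*)=0$. Since $\nabla\phi_*\in\mathrm L^{10}$, we have $\rho_*\in\mathrm W^{1,10/7}_{\rm loc}$, and $\rho_*\,e^{V+\phi_*}$ has zero gradient.\end{proof}

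From now on, and until the end of Section~\ref{Sec:Conv}, we assume that $\chi<1$ and that $V=\frac12|x|^2$ in~\eqref{Macro}. Let
\[
W:=-\log\ri\,,\qquad\sigma:=\rho-\ri\,,\qquad\psi:=4\chi\log|\cdot|*\sigma\,,\qquad h:=\Ent(f|f_\infty)\,.
\]
The next lemma is a linear estimate. Optimal transport is used to obtain entropic hypocoercivity by J.~Lu~\cite{Lu}, and closely related space-time inequalities are due to B.~Li and J.~Lu~\cite{LL}. We give a direct proof, which combines D.~Cordero-Erausquin's transport argument~\cite{CE} with D.~Serre's idea~\cite{Se} of testing conservation laws against a Brenier map in space-time.

\begin{lemma}\label{Lem:Garding} There is a constant $C$, depending only on $M$, such that on every window
\[
\overline h\le C\,\D+C\int_0^1\omega\int\rho\,|\nabla\psi|^2\,dx\,ds\,.
\]
\end{lemma}
\begin{proof} Since $h=\Ent(f|\rho\,G)+\Ent(\rho|\ri)$, by~\eqref{Fisher} it is enough to estimate $\Ent(r|r_\infty)$, where $r=\omega\,\rho$ and $r_\infty=\omega\,\ri$ are probability densities in $z=(s,x)\in(0,1)\times\R^2$. Write $r_\infty=e^{-U}$. As $-\log\omega$ is convex and $\nabla^2W$ is bounded, $\nabla^2U\ge-\Lambda$ for some $\Lambda>0$. System~\eqref{Macro} takes the form
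\[
\nabla_z\cdot(r\,A)=r\,(B-\nabla_zU)\,,\qquad A=\begin{pmatrix}1&u^{\mathsf T}\\u&u\otimes u+\Theta\end{pmatrix},\qquad B=\Big(0,\ \big(\tfrac{\omega'}\omega-a\big)\,u-\nabla\psi\Big)\,.
\]
1) Let $r_1$ be a probability density with compact support in $(0,1)\times\R^2$ and finite entropy. Let $\nabla\Psi$ be the Brenier map from $r$ to $r_1$, with $\Psi$ convex and Lipschitz on $\R^3$. Set $\zeta=z-\nabla\Psi$ and $\mathsf d^2=\int r\,|\zeta|^2$, the squared Wasserstein distance. We test the equation with $z-\nabla\Psi_\varepsilon$, where $\Psi_\varepsilon$ is a mollification of $\Psi$. This is legitimate because $\omega$ vanishes at the endpoints and second moments are finite. Since $A:\nabla^2\Psi_\varepsilon\ge0$, Fatou's lemma gives
\[
\int r\operatorname{tr}A\ge\int r\,A:\nabla^2\Psi+\int r\,(\nabla U-B)\cdot\zeta\,,
\]
where $\nabla^2\Psi$ is the Alexandrov Hessian. We have $A:\nabla^2\Psi\ge3+\log\det A+\log\det\nabla^2\Psi$ and $\operatorname{tr}A-3-\log\det A=|u|^2+q(\Theta)$. The Monge-Amp\`ere equation $r=r_1(\nabla\Psi)\det\nabla^2\Psi$ holds $r$-a.e.~\cite{Mc}, so that
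\[
\log\det\nabla^2\Psi+\nabla U\cdot\zeta\ge\log\frac r{r_\infty}-\log\frac{r_1}{r_\infty}(\nabla\Psi)-\frac\Lambda2\,|\zeta|^2\,.
\]
It follows that
\begin{equation}\label{HWI}
X:=\Ent(r|r_\infty)-\Ent(r_1|r_\infty)\le2\,\D+\frac\Lambda2\,\mathsf d^2+\nrm B{\mathrm L^2(r)}\,\mathsf d\,.
\end{equation}
By truncation,~\eqref{HWI} holds for every $r_1$ with finite relative entropy and finite second moment.

\smallskip\noindent2) The function $W-\frac12|x|^2$ is Lipschitz. Mollifying it at a large scale, we see that $W$ is a bounded perturbation of a uniformly convex function. By the Bakry-\'Emery and Holley-Stroock criteria, $\ri$ satisfies a logarithmic Sobolev inequality. The semigroup $P_\tau$ of $\partial_\tau\rho=\nabla\cdot(\nabla\rho+\rho\,\nabla W)$ therefore contracts $\Ent(\cdot|\ri)$ by a factor $e^{-c\tau}$. Moreover, the squared Wasserstein distance from $\rho$ to $P_\tau\rho$ is at most $\tau$ times the decrease of entropy, see~\cite{OV}. With $r_1=\omega\,P_\tau\rho$, this means that
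\[
X\ge(1-e^{-c\tau})\,\Ent(r|r_\infty)\,,\qquad\mathsf d^2\le\tau\,X\,.
\]
For $\tau=1/(2\Lambda)$,~\eqref{HWI} becomes $X\le4\,\D+2\,\tau\nrm B{\mathrm L^2(r)}^2$. We conclude using~\eqref{Fisher} and the boundedness of $\omega'^2/\omega$.\end{proof}

We also need the nondegeneracy of $\ri$. It is part of the spectral analysis of~\cite{CD}, and we include a short proof.

\begin{lemma}\label{Lem:Nondeg} Let $\sigma\in\mathrm L^2(\ri^{-1}dx)$ with $\int\sigma\,dx=0$. If $\sigma/\ri+4\chi\log|\cdot|*\sigma$ is constant, then $\sigma=0$.\end{lemma}
\begin{proof} The function $b=\sigma/\ri$ is smooth, grows at most logarithmically and solves $\Delta b+M\ri\,b=0$. Let $r=|x|$ and $w=W'(r)\ge r$. Then $(r\,w)'=r\,(2+M\ri)$, and differentiating $\Delta W=2+M\ri$ shows that $w\,x_1/r$ solves the same equation as $b$. If $b_j(r)$ is a real Fourier coefficient of $b$ of order $j\ge1$, then $y=b_j/w$ solves
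\[
(r\,w^2\,y')'=(j^2-1)\,w^2\,y/r\,.
\]
For the radial part, $m(r)=\int_{|x|<r}\sigma\,dx$ solves $\big(m'/(r\ri)\big)'+M\,m/r=0$, so that $y=m/(r^2\ri)$ solves
\[
(r^3\ri\,y')'=2\,r^3\ri\,y\,.
\]
Here $m=O(\ri\log r)$ as $r\to\infty$, because $\int\sigma\,dx=0$. In both cases we have an equation $(p\,y')'=p_1\,y$ with $p>0$ and $p_1\ge0$, such that $p\,y\,y'\to0$ as $r\to0$ and $y\to0$ as $r\to\infty$. Since $(p\,y\,y')'\ge0$, the function $y^2$ is nondecreasing. Hence $y=0$.\end{proof}

\subsection{Subcritical masses: convergence}\label{Sec:Conv}

We treat~\eqref{VPFP} with $\kappa=1$ and~\eqref{Resc} together. By Section~\ref{Sec:Sub} and~\eqref{Interp}, $\nrm\rho{5/3}$ and $\mathsf m$ are bounded. The relative free energy is
\begin{equation}\label{Rel}
\mathcal H:=\E[f]-\mathcal F[\ri]=h+\mathcal P[\sigma]=h-\frac1{2M}\nrm{\nabla\psi}2^2\,,\qquad\mbox{so that}\quad0\le\mathcal H\le h\,.
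\end{equation}

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Main} (i) and (ii)] 1) \emph{The entropy tends to zero.} There is a sequence of windows going to infinity along which $\D\to0$. For $\kappa=1$, this follows from $\int_0^\infty I\,dt<\infty$. For~\eqref{Resc}, we have $a\sim\gamma R\sim s$, so that $\int_0^\infty(1+a^2)\,I\,\frac{ds}{1+s}<\infty$, and we use the divergence of the harmonic series. By Lemma~\ref{Lem:Limit} and the uniqueness of $\ri$, $\sup_s\nrm{\sigma(s)}*\to0$ on these windows.

The kernel $x/|x|^2$ is the sum of a function with arbitrarily small $\mathrm L^{5/3}$ norm and a function in $\mathrm W^{1,\infty}\cap\mathrm L^3$. Hence $\nrm{\nabla\psi}5\to0$, and
\[
\int\rho\,|\nabla\psi|^2\,dx\le\nrm\rho{5/3}\nrm{\nabla\psi}5^2\to0
\]
uniformly on these windows. Lemma~\ref{Lem:Garding} gives $\overline h\to0$. By~\eqref{Rel} and either~\eqref{Energy} or~\eqref{AlmostMon}, $\mathcal H(t)\to0$ as $t\to\infty$.

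Under our bounds, $\mathcal P$ is weakly continuous and $\mathcal F$ is weakly lower semicontinuous. Every weak limit point of $\rho(t)$ thus minimizes $\mathcal F$, and is equal to $\ri$. Then $\mathcal P[\sigma]\to0$ and $h(t)\to0$.

If $\kappa=0$, Pinsker's inequality shows that $\tilde f(t)\to f_\infty$ in $\mathrm L^1$. Since $R'\to0$ and $R^2\sim2t/\gamma$, this proves (ii), together with Lemma~\ref{Lem:Decay}. From now on, $\kappa=1$.

\smallskip\noindent2) \emph{The force near equilibrium.} Write $\sigma=\sigma_0+\sigma_1$ with $\sigma_1=(\rho-2\ri)_+$, and accordingly $\psi=\psi_0+\psi_1$. Let $\mathcal X=\mathrm L^2(\ri^{-1}dx)$ and $K=\sup_t\nrm{f(t)}\infty$. The pointwise bound
\[
\rho\log\frac\rho\ri-\rho+\ri\ge c\,\Big(\frac{\sigma_0^2}\ri+\rho\,\mathbf 1_{\rho>2\ri}\Big)\,,
\]
combined with~\eqref{Interp} and~\eqref{Gauss} on the set $\{\rho>2\ri\}$, gives
\[
\nrm{\sigma_0}{\mathcal X}^2+\nrm{\sigma_1}1\le C\,h\,,\qquad\nrm{\sigma_1}2^2\le C\,K\,h\,.
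\]
By the Hardy-Littlewood-Sobolev inequality, $\nrm{\nabla\psi_0}4^2\le C\,h$ and $\nrm{\nabla\psi_1}4^2\le C\nrm{\sigma_1}1\nrm{\sigma_1}2$. Since $\rho\le2\ri+\sigma_1$, we obtain, when $h\le1$,
\begin{equation}\label{Force}
\int\rho\,|\nabla\psi|^2\,dx\le4\int\ri\,|\nabla\psi_0|^2\,dx+C_K\,h^{3/2}\,.
\end{equation}
The operator $\sigma_0\mapsto\nabla\psi_0$ is compact from $\mathcal X$ to $\mathrm L^2(\ri\,dx)$. Indeed, the part $|x-y|<\varepsilon$ of its kernel has norm $O(\varepsilon)$ and the remainder is Hilbert-Schmidt. By Ehrling's lemma, for every $\eta>0$,
\begin{equation}\label{Ehrling}
\int\ri\,|\nabla\psi_0|^2\,dx\le\eta\,h+C_\eta\nrm{\sigma_0}*^2\,,
\end{equation}
where $C_\eta$ does not depend on the solution.

\smallskip\noindent3) \emph{An entropy -- entropy production inequality.} We claim that there is a constant $C_0=C_0(M,\gamma)$ such that, for every solution, $\overline h\le C_0\,\D$ on all sufficiently late windows. Otherwise, for each $n$ there is a solution with arbitrarily late windows on which $\varepsilon_n^2:=\overline h>n\,\D$. By Step 1, we can choose such a window with $(1+C_K)\sup h^{1/2}\le1/n$.

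Along a subsequence, $\overline{\sigma_0}/\varepsilon_n$ converges weakly in $\mathcal X$, hence for $\nrm\cdot*$, to some $\sigma_*$. As $\nrm{\overline{\sigma_1}}1\le C\,\varepsilon_n^2$, we have $\int\sigma_*\,dx=0$. By~\eqref{Sym} and Pinsker's inequality, $|\int\sigma\,\nabla\psi\cdot\xi\,dx|\le C_\xi\,h$. Hence~\eqref{Test} reads
\[
\int\overline\sigma\,(\nabla\cdot\xi-\nabla W\cdot\xi)\,dx-\int\ri\,\nabla\overline\psi\cdot\xi\,dx=o(\varepsilon_n)\,.
\]
Both terms are integrals of $\overline\sigma$ against fixed bounded functions. Dividing by $\varepsilon_n$ and passing to the limit, we find that $\sigma_*/\ri+4\chi\log|\cdot|*\sigma_*$ is constant. By Lemma~\ref{Lem:Nondeg}, $\sigma_*=0$, so that $\nrm{\overline\sigma}*=o(\varepsilon_n)$. By~\eqref{Slow},
\[
\nrm{\sigma_0(s)}*\le\nrm{\overline\sigma}*+\sqrt\D+C\,h(s)\,,\qquad\mbox{hence}\quad\int_0^1\omega\nrm{\sigma_0}*^2\,ds=o(\varepsilon_n^2)\,.
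\]
Lemma~\ref{Lem:Garding},~\eqref{Force} and~\eqref{Ehrling} now give $\varepsilon_n^2\le C\,\eta\,\varepsilon_n^2+o(\varepsilon_n^2)$, a contradiction if $\eta$ is small.

\smallskip\noindent4) \emph{Conclusion.} Let $C_2=C_0\,(1+\gamma^2)/\gamma$. On the window $(t,t+1)$ with $t$ large,~\eqref{Energy} and~\eqref{Rel} give
\[
\mathcal H(t+1)\le\overline h\le C_2\,\big(\mathcal H(t)-\mathcal H(t+1)\big)\,.
\]
Thus $\mathcal H(t)$ and $\overline h$ are $O(e^{-\lambda t})$ with $\lambda=\log(1+1/C_2)$. Finally, by~\eqref{Fisher} and~\eqref{Force},
\[
h'=-\,\gamma\,I-\int\rho\,u\cdot\nabla\psi\,dx\le\frac1{4\gamma}\int\rho\,|\nabla\psi|^2\,dx\le C\,h
\]
for $t$ large. Hence $h(t+1)\le C\,\overline h$, and (i) follows.\end{proof}

\subsection{Critical and supercritical masses}\label{Sec:Super}

We return to the original variables. Since $\int\rho\,x\cdot\nabla\phi\,dx=2\chi$, we have the \emph{virial identity} (see~\cite{CS})
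\begin{equation}\label{Virial}
\mathsf m''+\gamma\,\mathsf m'+2\,\kappa\,\mathsf m=2\,\mathsf e-4\chi\,.
\end{equation}

\noindent$\bullet$ \textit{\textbf{Critical case.}} Let $\chi=1$. By~\eqref{logHLS}, $\E\ge\Ent(f|\rho\,G)-C$. Hence $\mathsf e$ is bounded, $I\in\mathrm L^1(0,\infty)$ and, by~\eqref{Fisher}, $\mathsf e-2\in\mathrm L^2(0,\infty)$.

If $\kappa=1$,~\eqref{Virial} is the equation of a damped oscillator with a square integrable forcing, so that $\mathsf m(t)\to0$. This proves (iii). In particular $\nrm{\rho(t)}2\to\infty$, and $f$ is unbounded by~\eqref{Interp}.

If $\kappa=0$, assume that $f$ is bounded. Then $\rho$ is bounded in $\mathrm L^2$ and $\mathcal P$ is bounded from below. By~\eqref{Energy} and~\eqref{Virial},
\[
\frac d{dt}\left(\frac12\iint|\gamma\,x+v|^2f\,dx\,dv+\mathcal P\right)=2\,\gamma\,(1-\chi)=0\,,
\]
so that $\mathsf m$ is bounded. Lemma~\ref{Lem:Limit} produces a solution $\rho_*$ of~\eqref{PB} with $V=0$ and finite second moment. But the upper bound on $\phi_*$ gives $\rho_*\ge c\,(1+|x|)^{-4}$, a contradiction.

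\medskip\noindent$\bullet$ \textit{\textbf{Supercritical case.}} Let $\chi>1$. What remains of Theorem~\ref{Thm:Main} is (iv).

\begin{proof}[\bf Proof of Theorem~\ref{Thm:Main} (iv)] 1) We multiply~\eqref{Virial} by $\vartheta(t)=1-e^{\gamma(t-T)}$ and integrate over $[0,T]$. Since $\vartheta''=\gamma\,\vartheta'$, $\vartheta(T)=0$ and $\vartheta'(T)<0$, we get $\int_0^T\vartheta\,(\mathsf e-2\chi)\,dt\ge-\,C$. By~\eqref{Fisher} and convexity,
\[
I\ge\frac{(\mathsf e-2)^2}{\mathsf e}\ge\frac{2\,(\chi-1)^2}\chi+\Big(1-\frac1{\chi^2}\Big)\,(\mathsf e-2\chi)\,.
\]
As $0\le\vartheta\le1$ and $\int_0^T\vartheta\,dt\ge T-1/\gamma$, we deduce from~\eqref{Energy} that
\begin{equation}\label{Down}
\E[f(T)]\le C-\frac{2\,\gamma\,(\chi-1)^2}\chi\,T\quad\forall\,T\ge0\,.
\end{equation}
2) Comparison with the Maxwellian of temperature $b>0$ gives
\begin{equation}\label{Temp}
\int\rho\log\rho\,dx\le\iint f\log f\,dx\,dv+\frac{\mathsf e}{2\,b}+\log(2\pi b)\,.
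\end{equation}
With $b=\chi$ and~\eqref{logHLS}, this yields $\E\ge-\,(\chi-1)\iint f\log f-C$. Since $\iint f\log f\le\log\nrm f\infty$, the lower bound on $\nrm{f(t)}\infty$ follows from~\eqref{Down}. With $b=2\chi$, and using~\eqref{MaxP},~\eqref{logHLS}, the second identity in~\eqref{Energy} and $|\mathsf m'|\le2\sqrt{\mathsf m\,\mathsf e}$, we also get the following bounds, which hold for any mass:
\begin{equation}\label{Growth}
\mathsf e(t)\le C\,(1+t)\,,\qquad\mathsf m(t)\le C\,(1+t)^3\,.
\end{equation}
3) Let $0<M'<8\pi$ and $p=M'/(4\pi)<2$. Assume that, at time $t$ and for some $r\le1$, every disk $B=B(x,r)$ satisfies $m_x:=\int_B\rho\,dy\le M'/M$. By Jensen's inequality,
\[
p\int_B\rho(y)\log\frac r{|x-y|}\,dy\le\int_B\rho\log\frac{r^2\rho}{m_x}\,dy+m_x\log\frac{2\pi}{2-p}\le\int_B\rho\log_+\rho\,dy+C\,.
\]
We integrate against $\rho(x)\,dx$. Since $2\chi\,M'/M=p$, we obtain $\mathcal P\ge2\chi\log r-\int\rho\log_+\rho\,dx-C$. Therefore, by~\eqref{Gauss} and~\eqref{Growth},
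\[
\E[f(t)]\ge2\chi\log r-C\log(2+t)\,.
\]
If $r=e^{-\lambda t}$ with $\lambda<\gamma\,(1-1/\chi)^2$, this contradicts~\eqref{Down} for $t$ large.\end{proof}

\subsection{Extension to confining potentials with logarithmic growth}\label{Sec:Log}

Finally, let $\mu(x)=\pi^{-1}(1+|x|^2)^{-2}$ and $V=-\,\beta\log\mu$. According to~\cite[Corollary~2]{DoLi}, the free energy is bounded from below if $M\le8\pi$ and $\beta\ge1-\frac M{8\pi}$. For $M<8\pi$, the same condition controls the kinetic dynamics, the borderline value of $\beta$ included.

\begin{corollary}\label{Cor:Log} Let $M<8\pi$, $\beta\ge1-\frac M{8\pi}$ and $V=-\,\beta\log\mu$. Every solution of~\eqref{VPFP} is bounded uniformly in time. The family $(\rho(t))_{t\ge0}$ is weakly relatively compact in $\mathrm L^1(\R^2)$, and all its limit points as $t\to\infty$ solve~\eqref{PB}.\end{corollary}
\begin{proof} Since $\mu\le1$, Inequality~\eqref{logHLS} gives, as in the attractive range of~\cite{DoLi},
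\[
\E[f]\ge\Ent(f|\rho\,G)+(1-\chi)\,\Ent(\rho|\mu)-\chi\,(1+\log\pi)\,.
\]
By~\eqref{Energy}, $I\in\mathrm L^1(0,\infty)$, and $\mathsf e$ and $\Ent(\rho|\mu)$ are bounded. The last bound controls $\int\rho\log_+\rho\,dx$. It also controls $\int\rho\log(2+|x|)\,dx$, because $\mu$ has a finite first moment. As $\nabla V$ is bounded, Theorem~\ref{Thm:Bound} applies with $\kappa=0$. We conclude by~\eqref{Interp} and Lemma~\ref{Lem:Limit}.\end{proof}

\end{document}
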